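\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Bir}{{\rm Bir}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bk}{{\mathbf{k}}}
\newcommand{\dto}{\dashrightarrow}

\begin{document}

\title[Recursive inequalities and the Tits alternative]{Recursive inequalities and the Tits alternative for birational groups}
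\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tits alternative for the group of birational self-maps of a variety of any dimension in characteristic zero: each subgroup is virtually solvable or contains a non-abelian free group. This covers all Cremona groups and all groups of polynomial automorphisms. It also solves the Burnside problem for birational groups.

The proof has two parts.
(1). In any characteristic, if a finitely generated birational group has no free subgroup, then on a subgroup of finite index the first dynamical degree is a maximum of characters. We show this by playing ping-pong with recursive inequalities.
(2). On a rationally connected variety, a finitely generated group with subexponential degree growth is built from linear groups of bounded dimension and from birational groups in smaller dimension.
\end{abstract}

\maketitle
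\tableofcontents

\section{Introduction}

Throughout the paper, $\bk$ is an algebraically closed field and $X$ is a projective variety over $\bk$ of dimension $d\geq 1$. We study the subgroups of the group $\Bir(X)$ of birational self-maps of $X$. The main examples are the Cremona group $\Bir(\P^d)$ and its subgroup $\Aut(\A^d)$. A \emph{free subgroup} always means a non-abelian one.

\subsection{The Tits alternative}
Tits \cite{Tits} proved that a linear group in characteristic zero is virtually solvable or has a free subgroup. Birational groups are in general not linear, and a central problem is to find out which properties of linear groups they keep (see the survey \cite{CantatSurvey}).

\begin{que}\label{quetits}
Does $\Bir(X)$ satisfy the Tits alternative?
\end{que}

\subsubsection{Our result}
We answer Question \ref{quetits} in characteristic zero. Say that a group is \emph{$c$-virtually solvable} if it has a solvable subgroup whose index and derived length are both at most $c$.

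\begin{thm}\label{thmmain}
Assume that ${\rm char}\,\bk=0$. There is a constant $c$ such that every subgroup of $\Bir(X)$ either has a free subgroup or is $c$-virtually solvable. If $X$ is rationally connected, then $c$ depends only on $d$.
\end{thm}

The subgroup need not be finitely generated. Standard facts on solvable groups, including the Milnor--Wolf theorem, give the following consequences.

\begin{cor}
Assume that ${\rm char}\,\bk=0$, and let $G$ be a finitely generated subgroup of $\Bir(X)$.
\begin{enumerate}
\item If every element of $G$ has finite order, then $G$ is finite.
\item The word growth of $G$ is polynomial or exponential.
\item If $G$ is amenable, then $G$ is virtually solvable.
\end{enumerate}
\end{cor}

\subsubsection{Previous results}
In dimension two, the Tits alternative is due to Lamy \cite{Lamy} for $\Aut(\A^2_{\C})$ and to Cantat \cite{Cantat} for finitely generated groups of birational maps. Urech \cite{Urech} removed the finite generation hypothesis. The proofs for birational maps use an action on a hyperbolic space of infinite dimension, which is special to surfaces.

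In higher dimension, the alternative holds for automorphism groups of complex projective varieties \cite{CWZ}, for birational groups of hyperk\"ahler manifolds \cite{Oguiso}, and for the tame automorphism groups of ${\rm SL}_2$ and $\A^3$ \cite{BFL,LP}. Bass and Lubotzky \cite{BL} solved the Burnside problem for groups of regular automorphisms. To our knowledge, Question \ref{quetits} was open for $\Bir(\P^3)$ and for $\Aut(\A^3)$.

\subsection{Dynamical degrees in groups}
Fix an ample line bundle $H$ on $X$. The \emph{degree} of $g\in \Bir(X)$ is $\deg g:=(g^*H\cdot H^{d-1})$, and its \emph{first dynamical degree} is $\la_1(g):=\lim (\deg g^n)^{1/n}$ \cite{DS,Truong,Dang}. For a subset $S$ of a group, $S^n$ is the set of products of $n$ elements of $S$. We call a subgroup $G\subseteq\Bir(X)$ \emph{slow} if
$$\lim_{n\to\infty}\max_{g\in S^n}(\deg g)^{1/n}=1$$
for every non-empty finite subset $S\subseteq G$. The next result holds in every characteristic.

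\begin{thm}\label{thmchar}
Let $G\subseteq \Bir(X)$ be a finitely generated group with no free subgroup. Then there are a subgroup $G_1$ of index at most $d!$ and homomorphisms $\chi_1,\dots,\chi_d:G_1\to\R_{>0}$ such that
$$\la_1(g)=\max_i\chi_i(g)\quad\text{for all } g\in G_1.$$
The set $G_0:=\{g\in G_1|\,\,\la_1(g)=1\}$ is the common kernel of the $\chi_i$, and it is slow.
\end{thm}

For automorphisms of compact K\"ahler manifolds, a statement of this kind was conjectured by Keum, Oguiso and Zhang \cite{KOZ} and proved by Zhang \cite{ZhangDQ}, together with a bound for the rank of $G_1/G_0$ which we do not address. In that setting the group acts linearly on the cohomology. No such finite dimensional representation is available for birational maps.

\subsubsection{Strategy of the proof}
For a single map $f$ and large $m$, Xie \cite[Section 3]{Xie} used Siu's inequality to bound $(f^{m})^*H$ by a combination of $H$ and $(f^{2m})^*H$. Iterating such a \emph{recursive inequality} gives lower bounds for degrees. We prove a version for two different maps. Iterated along a reduced word, it shows that the word is not the identity.

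To use it we need maps in general position. If there are none, an argument of Furstenberg \cite{Furstenberg} gives a face of an ultrapower of the nef cone which has finite orbit. The intersection form then splits into two forms of smaller degree, and we conclude by induction. These forms need not come from varieties, so we work with the abstract Hodge--Lorentz packages of Hu and Jiang \cite{HJ,Hu}.

\subsection{Slow groups}
After Theorem \ref{thmchar}, it remains to understand slow groups. The essential case is the following one.

\begin{thm}\label{thmslow}
For every $d\geq 2$ there is an integer $n$ with the following property. Let $X$ be a rationally connected complex variety of dimension $d$, and let $\Gamma\subseteq\Bir(X)$ be finitely generated and slow. Then there is a homomorphism $\Gamma\to\GL_n(\C)$ whose kernel either embeds in $\GL_n(\C)$, or preserves a fibration $X\dto R$ with $0<\dim R<d$ and rationally connected general fibers.
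\end{thm}

\subsubsection{Strategy of the proof}
A slow group almost preserves a big and nef class $L$. As in the Noether--Fano method, we scale $L$ so that $K+L$ is on the boundary of the pseudo-effective cone. The minimal model program gives a curve class of bounded $L$-degree on which $K+L$ vanishes. Then $K+L$ is very small on the translates of this class by short words.

If these translates are not all contracted by a common fibration, we show that a suitable model of $X$ lies in a bounded family (Proposition \ref{probounded}). This extends, from Calabi--Yau pairs to almost Calabi--Yau pairs, the induction along Fano type fibrations used by Birkar \cite{BirSing}, and it depends on his boundedness theorems. It follows that the translates span a space of bounded dimension, on which $\Gamma$ acts linearly.

\subsection{Further problems}
The group $\PGL_2(\overline{\mathbb F}_p)$ shows that Theorem \ref{thmmain} fails in positive characteristic. For linear groups, finite generation restores the alternative.

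\begin{que}
Do finitely generated subgroups of $\Bir(X)$ satisfy the Tits alternative in positive characteristic?
\end{que}

Our construction of free subgroups uses an ultrafilter and is not effective.

\begin{que}
Let $S\subseteq \Bir(\P^d_{\C})$ be a finite symmetric set containing $1$ which generates a group that is not virtually solvable. Is there an integer $m$, depending only on $d$, such that two elements of $S^m$ generate a free subgroup?
\end{que}

\section{Birational models}\label{secmodels}

\subsection{Line bundles}
We use the notation of \cite{Xie}. A \emph{model} of $X$ is a normal projective variety with a birational map to $X$. We let $\widetilde{\Pic}(X)$ be the inductive limit of the Picard groups of the models under pullback, and set $\widetilde{\Pic}(X)_{\R}:=\widetilde{\Pic}(X)\otimes\R$. Intersection numbers and the properties nef, big and pseudo-effective make sense in this limit. We write $L\leq M$ when $M-L$ is pseudo-effective.

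The group $\Bir(X)$ acts on the left on $\bk(X)$ and on $\widetilde{\Pic}(X)_{\R}$, with $g$ acting as $(g^{-1})^*$. This action preserves all the notions above.

\subsection{Packages}
The following definition is a variant of those in \cite{HJ,Hu}.

\begin{defi}
A \emph{package} of degree $d\geq1$ is a convex cone $\sN\ni 0$ spanning a real vector space, with a symmetric $d$-linear form $(D_1\cdots D_d)$ on this space, such that:
\begin{enumerate}
\item the form is non-negative on $\sN^d$, and some $L\in\sN$ is \emph{big}, i.e. $(L^d)>0$;
\item if $d\geq 2$ and $N_3,\dots,N_d\in\sN$, the bilinear form $(x\cdot y\cdot N_3\cdots N_d)$ is not positive definite on any plane.
\end{enumerate}
An \emph{action} of a group $G$ on the package is a linear action preserving $\sN$ such that each $g\in G$ multiplies the form by a number $\chi(g)>0$.
\end{defi}

By the Hodge index theorem, the nef cone of $\widetilde{\Pic}(X)_{\R}$ is a package, and $\Bir(X)$ acts on it with $\chi=1$. In any package, write $D\preceq D'$ if $((D'-D)\cdot N_2\cdots N_d)\geq 0$ for all $N_i\in\sN$. An action preserves this relation. Set $C:=2^{d^2}$.

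\subsection{Siu's inequalities}
The next lemma is known (see \cite{HX}; we follow the proof given in \cite{HS}).

\begin{lem}\label{lemsiu}
Let $L$ be big and let $A_1,\dots,A_k,B_1,\dots,B_{d-k}\in\sN$. Then
$$(L^d)(A_1\cdots A_k\cdot B_1\cdots B_{d-k})\leq C(A_1\cdots A_k\cdot L^{d-k})(L^k\cdot B_1\cdots B_{d-k}).$$
In particular, for $D\in\sN$,
\begin{equation}\label{equsiu}
D\preceq C\frac{(D\cdot L^{d-1})}{(L^d)}L.
\end{equation}
If $M$ is also big, the sequence $(M^i\cdot L^{d-i})$, $i=0,\dots,d$, is positive and log-concave.
\end{lem}

\begin{proof}
Let $b$ be a bilinear form as in (2) and let $x,y,z\in\sN$ with $b(x,x)>0$. Write $y=ux+y'$ and $z=vx+z'$ with $y',z'\in x^{\perp}$. As $b$ is negative semi-definite on $x^{\perp}$, we have $b(x,y)^2\geq b(x,x)b(y,y)$. We also have $-b(y',y')\leq u^2b(x,x)$ and $-b(z',z')\leq v^2b(x,x)$. So the Cauchy--Schwarz inequality gives
$$b(x,x)b(y,z)\leq 2b(x,y)b(x,z).$$

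By adding a small multiple of $L$ to all the classes, we may assume that the numbers $a_{i,j}:=(A_1\cdots A_i\cdot B_1\cdots B_j\cdot L^{d-i-j})$ are positive. We have just shown that $a_{i,j}a_{i+1,j+1}\leq 2a_{i+1,j}a_{i,j+1}$. The product of these inequalities over $0\leq i<k$ and $0\leq j<d-k$ is the first statement, and (\ref{equsiu}) is the case $k=1$. Positivity follows from (\ref{equsiu}), and log-concavity from $b(x,y)^2\geq b(x,x)b(y,y)$.
\end{proof}

\subsection{Degrees}
Let $G$ act on a package. Fix a big class $H$ with $(H^d)=1$ and set
$$\delta_i(g):=((gH)^i\cdot H^{d-i}).$$
Thus $\delta_0=1$ and $\delta_d=\chi$. Log-concavity and Lemma \ref{lemsiu} with $L=gH$ give
\begin{equation}\label{equsub}
\delta_i(g)\leq\delta_1(g)^i\quad\text{and}\quad \delta_i(gh)\leq C\delta_i(g)\delta_i(h).
\end{equation}
So multiplying $g$ on either side by a fixed element changes $\delta_i(g)$ by a bounded factor. For a non-empty finite set $S\subseteq G$, define
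$$\rho(S):=\lim_{n\to\infty}\max_{g\in S^n}\delta_1(g)^{1/n}.$$
The limit exists by (\ref{equsub}), and it is independent of $H$ by (\ref{equsiu}). Hence, for every big class $L$ and every $n\geq 1$,
\begin{equation}\label{equfekete}
\rho(S)^n\leq C\max_{g\in S^n}\frac{(gL\cdot L^{d-1})}{(L^d)}.
\end{equation}

\section{Recursive inequalities and free subgroups}\label{secpingpong}
Let $G$ act on a package of degree $d$. Let $s\in\{1,\dots,d\}$ be the largest integer for which there is $c_0>0$ with
\begin{equation}\label{equconformal}
\delta_s(g)\geq c_0\,\delta_1(g)^s\quad\text{for all }g\in G.
\end{equation}
It is the analogue of the proximal dimension of a linear group. In this section we assume that $s<d$, and we set
$$\kappa(g):=\delta_{s+1}(g)/\delta_1(g)^{s+1}.$$
Then $\kappa(1)=1$, and $\inf_G\kappa=0$ by the choice of $s$.

\subsection{A recursive inequality for two maps}
The proof of the following lemma adapts the method of \cite[Section 3]{Xie}.

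\begin{lem}\label{lemrec}
For every $c>0$ there is $B\geq 1$ such that, for all $u,v\in G$ with $\delta_1(uv)\geq c\,\delta_1(u)\delta_1(v)$, we have
$$H\preceq B\Big(\frac{vH}{\delta_1(v)}+\kappa(u)\delta_1(u)\,u^{-1}H\Big).$$
\end{lem}

\begin{proof}
Set $\theta:=vH/\delta_1(v)$, $q:=\delta_{s+1}(u)/\delta_s(u)$ and $N:=\theta+q\,u^{-1}H$. Keeping one term in the expansion of $(N^d)$ and using (\ref{equconformal}), we get
$$\chi(u)(N^d)\geq q^{d-s}\frac{\delta_s(uv)}{\delta_1(v)^s}\geq c_0c^sq^{d-s}\delta_1(u)^s.$$
By (\ref{equsiu}) we have $\theta\preceq CH$. By log-concavity, $q^{d-i}\delta_i(u)$ is maximal at $i=s$. Since $\chi(u)(H^i\cdot(u^{-1}H)^{d-i})=\delta_i(u)$, it follows that
$$\chi(u)(H\cdot N^{d-1})\leq (2C)^dq^{d-s}\delta_s(u)\leq (2C)^dq^{d-s}\delta_1(u)^s.$$
So $(H\cdot N^{d-1})/(N^d)\leq (2C)^d/(c_0c^s)$. We conclude by (\ref{equsiu}), because $q\leq \kappa(u)\delta_1(u)/c_0$.
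\end{proof}

\subsection{Ping-pong}

\begin{pro}\label{propingpong}
For every $c>0$ there is $\kappa_0>0$ with the following property. Let $x,y\in G$. Assume that $\kappa(u)\leq\kappa_0$ for the four letters $u=x^{\pm1},y^{\pm1}$, and that $\delta_1(uv)\geq c\,\delta_1(u)\delta_1(v)$ for every reduced word $uv$ of length two in these letters. Then $x$ and $y$ freely generate a free subgroup.
\end{pro}

\begin{proof}
Let $B$ be as in Lemma \ref{lemrec}. Pick $\kappa_0$ with $4B^2\kappa_0\leq 1$ and $C(2B)^{s+1}\kappa_0<1$. Let $u_1\cdots u_m$ be a reduced word with $m\geq1$. Set $w_j:=u_1\cdots u_j$ and
$$a_j:=\frac{\delta_1(w_j)}{\delta_1(u_1)\cdots\delta_1(u_j)}.$$
Then $a_0=a_1=1$. For $1\leq j<m$, apply $w_j$ to the inequality of Lemma \ref{lemrec} for $(u,v)=(u_j,u_{j+1})$, and intersect with $H^{d-1}$. This gives
$$a_j\leq B(a_{j+1}+\kappa_0a_{j-1}).$$
If $a_{j-1}\leq 2Ba_j$, then $B\kappa_0a_{j-1}\leq a_j/2$, and so $a_j\leq 2Ba_{j+1}$. By induction, $a_m\geq(2B)^{-m}$. By (\ref{equsub}),
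$$\kappa(w_m)\leq C^ma_m^{-s-1}\prod_{j=1}^m\kappa(u_j)\leq \big(C(2B)^{s+1}\kappa_0\big)^m<1.$$
Hence $w_m\neq1$.
\end{proof}

\section{Groups without free subgroups}\label{secflats}
In this section we prove the following result and deduce Theorem \ref{thmchar} from it.

\begin{thm}\label{thmabstract}
Let $G$ be a countable group with no free subgroup acting on a package of degree $d$. Then there are a subgroup $G'$ of finite index and homomorphisms $\chi_1,\dots,\chi_d:G'\to\R_{>0}$ such that
$$\rho(S)=\max\{\chi_i(g)|\,\, g\in S,\ 1\leq i\leq d\}$$
for every non-empty finite set $S\subseteq G'$.
\end{thm}

\subsection{Flats}
Assume that $d\geq2$. Fix a non-principal ultrafilter $\omega$ on the positive integers. Let $\sN^{\omega}$ be the cone of sequences $D=(D_n)$ in $\sN$ for which $(D_n\cdot H^{d-1})$ is bounded. By (\ref{equsiu}), the products of such sequences are bounded. Taking their limits along $\omega$ makes $\sN^{\omega}$ a package of degree $d$. The group $G$ acts on it termwise. The constant sequence $H$ is big, so the functions $\delta_i$ and $\rho$ are the same for $\sN$ and $\sN^{\omega}$.

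The \emph{rank} of $\theta\in\sN^{\omega}$ is the largest $k$ with $(\theta^k\cdot H^{d-k})>0$. By (\ref{equsiu}) it is independent of $H$, hence $G$-invariant. A \emph{test form} is a function on $\sN^{\omega}$ of the shape
$$\alpha(D)=\lim_{\omega}\,(D_n\cdot N_{2,n}\cdots N_{d,n}),$$
where $N_{i,n}\in\sN$ and $(H\cdot N_{2,n}\cdots N_{d,n})$ is bounded. The sequences $(N_{i,n})_n$ need not belong to $\sN^{\omega}$.

\begin{defi}
A \emph{flat} is the set of common zeros in $\sN^{\omega}$ of a family of test forms. Its \emph{rank} is the largest rank of its elements.
\end{defi}

Flats are convex cones. They are stable under intersection and are permuted by $G$. If $F$ has rank $k$, then every product with $k+1$ factors in $F$ vanishes. To see this, bound the other factors by multiples of $H$, and note that the sum of the $k+1$ factors has rank at most $k$.

\begin{lem}\label{lemflat}
Two flats $F\subseteq F'$ of the same rank are equal.
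\end{lem}

\begin{proof}
Let $k$ be the rank. Pick $\theta\in F$ of rank $k$ and let $\theta'\in F'$. Set $L:=\theta+\ep H$ with $0<\ep<1$. Then $(L^d)\geq\ep^{d-k}(\theta^k\cdot H^{d-k})$ and $(\theta'\cdot L^{d-1})=O(\ep^{d-k})$. Apply (\ref{equsiu}) to $\theta'_n$ and $\theta_n+\ep H$, and take the limit along $\omega$. For every test form $\alpha$ we get $\alpha(\theta')\leq C'(\alpha(\theta)+\ep\alpha(H))$, with $C'$ independent of $\ep$. So every test form vanishing on $F$ vanishes at $\theta'$.
\end{proof}

\subsection{General position}
Let $G$ be countable, and let $\mu$ be a symmetric probability measure on $G$ with full support. For $\Omega\subseteq G$, set $\nu(\Omega):=\lim_{\omega}\frac1n\sum_{j=1}^{n}\mu^{*j}(\Omega)$. This is a finitely additive probability measure, and
$$\nu(\Omega^{-1})=\nu(\Omega),\qquad \nu(\Omega)=\sum_{g\in G}\mu(g)\nu(g^{-1}\Omega).$$
The proof of the next lemma is Furstenberg's \cite{Furstenberg}, with flats in place of linear subspaces.

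\begin{lem}\label{lemfurst}
Assume that no flat of rank in $\{1,\dots,d-1\}$ has finite $G$-orbit. Let $(g_n)$ and $(h_n)$ be sequences in $G$. Then the set of $\gamma\in G$ satisfying
\begin{equation}\label{equtransv}
\lim_{\omega}\frac{\delta_1(g_n\gamma h_n)}{\delta_1(g_n)\delta_1(h_n)}>0
\end{equation}
has $\nu$-measure one.
\end{lem}

\begin{proof}
Set $\theta:=(h_nH/\delta_1(h_n))\in\sN^{\omega}$. Its rank is at least one. For a flat $F$, set $m(F):=\nu(\{\gamma|\,\,\gamma\theta\in F\})$. Then $m(F)=\sum_g\mu(g)m(g^{-1}F)$.

Let $k\geq1$ be the smallest rank of a flat with $m(F)>0$. By Lemma \ref{lemflat}, we have $m(F\cap F')=0$ for distinct flats $F,F'$ of rank $k$. So the sum of $m(F)$ over the flats of rank $k$ is at most $1$. The maximum of $m$ on these flats is therefore attained on a non-empty finite set. By the averaging formula, this set is $G$-invariant. Our assumption forces $k=d$.

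Now consider the test form
$$\alpha(D):=\lim_{\omega}\frac{(g_nD_n\cdot H^{d-1})}{\delta_1(g_n)}=\lim_{\omega}\frac{\chi(g_n)}{\delta_1(g_n)}(D_n\cdot(g_n^{-1}H)^{d-1}).$$
Its zero set $F$ is a flat which does not contain $H$. By Lemma \ref{lemflat}, applied with $F'=\sN^{\omega}$, it has rank less than $d$. So $m(F)=0$. The limit in (\ref{equtransv}) is $\alpha(\gamma\theta)$, and the lemma follows.
\end{proof}

\begin{pro}\label{proflat}
Assume that $s<d$ and that $G$ has no free subgroup. Then some flat of rank in $\{1,\dots,d-1\}$ has finite $G$-orbit.
\end{pro}

\begin{proof}
Assume not. We build a free subgroup in the way that is usual for linear groups \cite{Tits,BG}. For sequences $g,h$ in $G$, call $\gamma\in G$ \emph{good for $(g,h)$} if both $\gamma$ and $\gamma^{-1}$ satisfy (\ref{equtransv}). By Lemma \ref{lemfurst} and the symmetry of $\nu$, any finite set of pairs has a common good element.

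Pick a sequence $g$ with $\kappa(g_n)\to0$, and pick $\gamma_0$ good for $(g,g^{-1})$. Set $a:=g\gamma_0g^{-1}$. By (\ref{equsub}),
$$\delta_{s+1}(a_n^{\pm1})=O\Big(\kappa(g_n)\big(\delta_1(g_n)\delta_1(g_n^{-1})\big)^{s+1}\Big).$$
Hence $\lim_{\omega}\kappa(a_n^{\pm1})=0$. Pick $\gamma_1$ good for $(a,a)$ and $(a^{-1},a^{-1})$, and set $x:=a\gamma_1$. Pick $\gamma_2$ good for the four pairs $(x^{\pm1},x^{\pm1})$, and set $y:=\gamma_2x\gamma_2^{-1}$.

Multiplication by a fixed element changes each $\delta_i$ by a bounded factor. So $\lim_{\omega}\kappa(u_n)=0$ for $u=x^{\pm1},y^{\pm1}$, and
$$\lim_{\omega}\frac{\delta_1(u_nv_n)}{\delta_1(u_n)\delta_1(v_n)}>0$$
for every reduced word $uv$ in these letters. By Proposition \ref{propingpong}, $x_n$ and $y_n$ generate a free subgroup for some $n$. This is a contradiction.
\end{proof}

\subsection{Splitting along a flat}
Let $F$ be a flat of rank $k\in\{1,\dots,d-1\}$. Pick $\theta\in F$ with $(\theta^k\cdot H^{d-k})=1$.

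\begin{lem}\label{lemsplit}
For $D_1,\dots,D_k\in F$ and $N_1,\dots,N_{d-k}\in\sN^{\omega}$, we have
$$(D_1\cdots D_k\cdot N_1\cdots N_{d-k})=(D_1\cdots D_k\cdot H^{d-k})(\theta^k\cdot N_1\cdots N_{d-k}).$$
\end{lem}

\begin{proof}
By continuity we may add a small multiple of $\theta$ to each $D_i$ and a small multiple of $H$ to each $N_j$. Then the denominators below are positive.

The form $b(x,y):=(x\cdot y\cdot D_2\cdots D_k\cdot N_2\cdots N_{d-k})$ vanishes on the span of $D_1$ and $\theta$. If the linear forms $b(D_1,\cdot)$ and $b(\theta,\cdot)$ were independent, then $b$ would have signature $(2,2)$ on some subspace. So they are proportional, and the ratio
$$\frac{(D_1\cdot D_2\cdots D_k\cdot N_1\cdots N_{d-k})}{(\theta\cdot D_2\cdots D_k\cdot N_1\cdots N_{d-k})}$$
is independent of $N_1$. By symmetry it is independent of all the $N_j$. Replacing $D_2,\dots,D_k$ by $\theta$ in turn, we see that $(D_1\cdots D_k\cdot N_1\cdots N_{d-k})/(\theta^k\cdot N_1\cdots N_{d-k})$ is independent of the $N_j$. We evaluate it at $N_j=H$.
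\end{proof}

\begin{proof}[Proof of Theorem \ref{thmabstract}]
We use induction on $d$. If $s=d$, which is the case when $d=1$, then $\chi\leq\delta_1^d\leq\chi/c_0$. We take $\chi_i:=\chi^{1/d}$ for all $i$.

Assume that $s<d$. By Proposition \ref{proflat}, after passing to a subgroup of finite index, $G$ preserves a flat $F$ of rank $k\in\{1,\dots,d-1\}$. Let $\theta$ be as above. The cone $F$ with the form $(D_1\cdots D_k\cdot H^{d-k})$ is a package of degree $k$. The cone $\sN^{\omega}$ with the form $(\theta^k\cdot N_1\cdots N_{d-k})$ is a package of degree $d-k$. By Lemma \ref{lemsplit}, each $g\in G$ multiplies each of these two forms by a positive number. So $G$ acts on both packages. Their first degrees are
$$\delta'(g)=(g\theta\cdot\theta^{k-1}\cdot H^{d-k})\quad\text{and}\quad\delta''(g)=(\theta^k\cdot gH\cdot H^{d-k-1}).$$
Let $\rho'$ and $\rho''$ be the corresponding growth rates. By the induction hypothesis, it suffices to prove that $\rho=\max\{\rho',\rho''\}$.

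By (\ref{equsiu}), $\delta'$ and $\delta''$ are $O(\delta_1)$. So $\rho\geq\max\{\rho',\rho''\}$. For the converse, set $L_t:=H+t\theta$. Products with $k+1$ factors in $F$ vanish, so for each $g\in G$,
$$\lim_{t\to\infty}\frac{(gL_t\cdot L_t^{d-1})}{(L_t^d)}=\frac kd\,\delta'(g)+\frac{d-k}{d}\,\delta''(g).$$
By (\ref{equfekete}), $\rho(S)^n\leq C\max_{g\in S^n}\max\{\delta'(g),\delta''(g)\}$ for every $n$. We take $n$-th roots and let $n\to\infty$.
\end{proof}

\subsection{Dynamical degrees}

\begin{proof}[Proof of Theorem \ref{thmchar}]
Apply Theorem \ref{thmabstract} to the nef cone of $\widetilde{\Pic}(X)_{\R}$. We may assume that $G'$ is normal in $G$. As $\la_1(g)=\rho(\{g^{-1}\})$, there are $\ell_1,\dots,\ell_d\in{\rm Hom}(G',\R)$ such that $\log\la_1=\max_i\ell_i$ on $G'$, and their common kernel $N$ is slow.

The function $\max_i\ell_i$ on $G'$ determines the convex hull of the $\ell_i$. Since $\la_1$ is invariant under conjugation, $G$ permutes the vertices of this polytope. The subgroup $G_1$ fixing all the vertices contains $G'$ and has index at most $d!$. Each vertex extends to a homomorphism $G_1\to\R$, because $G'$ has finite index and so ${\rm Hom}(G_1,\R)={\rm Hom}(G',\R)^{G_1}$. Let $\chi_1,\dots,\chi_d$ be the exponentials of these extensions, repeated if necessary. As $\la_1(g^m)=\la_1(g)^m$, we get $\la_1=\max_i\chi_i$ on $G_1$.

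By (\ref{equsub}) we have $\la_1(g^{-1})\leq\la_1(g)^{d-1}$. So $\la_1(g)=1$ implies $\la_1(g^{-1})=1$, and $G_0$ is the common kernel of the $\chi_i$. It contains $N$ with finite index. For a finite set $S\subseteq G_0$, Schreier rewriting gives finite sets $S'\subseteq N$ and $S''\subseteq G_0$ with $S^n\subseteq (S')^nS''$ for all $n$. Hence $G_0$ is slow.
\end{proof}

\section{Boundedness of almost Calabi--Yau pairs}\label{secbounded}
In this section and the next one, $\bk=\C$.

\subsection{Pairs}
A \emph{pair} $(Y,\Theta)$ consists of a normal projective variety and an effective $\Q$-divisor with $K_Y+\Theta$ $\Q$-Cartier. We write $a(E,Y,\Theta)$ for the log discrepancy of a prime divisor $E$ over $Y$. The pair is \emph{$\ep$-lc} if all log discrepancies are at least $\ep$. A \emph{birational contraction} is a birational map whose inverse contracts no divisor. A subscript $Y$ denotes the pushforward to $Y$.

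We often omit pullbacks of $\Q$-Cartier divisors from the notation. So $\ord_ET$ is the coefficient of $E$ in the pullback of $T$. Given a dominant map $X\dto Z$ and a prime divisor $E$ over $X$ which does not dominate $Z$, the valuation $\ord_E$ restricts to $m\,\ord_D$ for a prime divisor $D$ over $Z$ and an integer $m\geq1$. We say that $E$ \emph{lies over $D$ with multiplicity $m$}.

Let $(W,\Delta)\dto (Y,\Delta_Y)$ be a birational contraction of pairs, and let $T\sim_{\Q}K_W+\Delta$. Then $K_W+\Delta-T$ and its pushforward are the divisors of the same rational pluricanonical form, up to a multiple. So for every $E$,
\begin{equation}\label{equcrepant}
a(E,W,\Delta)+\ord_ET=a(E,Y,\Delta_Y)+\ord_ET_Y.
\end{equation}

Let $H$ be very ample on a normal variety $Y$ of dimension $e\geq1$, and set $\deg_HD:=(D\cdot H^{e-1})$. Adjunction on a general curve section gives $\deg_HK_Y\geq-(e+1)(H^e)$. A finite linear projection to $\P^e$ shows that, for every effective $\Q$-divisor $D$,
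\begin{equation}\label{equdeg}
(\deg_HD)H-D\ \text{ is $\Q$-linearly equivalent to an effective divisor.}
\end{equation}

We use the following results of \cite{BCHM}. Let $(W,B)$ be a $\Q$-factorial klt pair with $B$ big and $K_W+B$ pseudo-effective, and let $W\to Y$ be a morphism.
\begin{itemize}
\item There is a \emph{good minimal model} $W\dto X'\to Z'$ over $Y$. Here $W\dto X'$ is a birational contraction which does not decrease log discrepancies, $X'$ is $\Q$-factorial, $X'\to Z'$ is a contraction, and $K_{X'}+B_{X'}$ is $\Q$-linearly equivalent to the pullback of a $\Q$-divisor on $Z'$ which is ample over $Y$. Taking $Y$ to be a point, we see that $K_W+B$ is $\Q$-linearly equivalent to an effective divisor.
\item The smallest $t\geq 0$ such that $K_W+tB$ is pseudo-effective is rational.
\item For any klt pair, any finite set of exceptional divisors of log discrepancy at most $1$ is the set of exceptional divisors of a birational morphism from a $\Q$-factorial variety.
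\end{itemize}

\subsection{Birkar's theorems}
Say that $(Y,\Theta,H)$ is \emph{$(r,\ep)$-bounded} if $(Y,\Theta)$ is an $\ep$-lc pair, $H$ is very ample, $(H^{\dim Y})\leq r$, and $H-(K_Y+\Theta)$ is ample. In this case $\deg_H\Theta\leq(\dim Y+2)r$.

\begin{thm}[Birkar]\label{thmbirkar}
Given $d,r$ and $\ep\in(0,1/2]$, there are integers $r',c,I$ and a rational number $\delta\in(0,1/2]$ such that the following hold in dimension at most $d$.
\begin{enumerate}
\item Let $(Y,\Theta)$ be $\ep$-lc and let $\pi:Y\to Z$ be a contraction with $-K_Y$ big over $Z$ and $K_Y+\Theta\sim_{\Q}\pi^*A$. Let $H_Z$ be very ample with $(H_Z^{\dim Z})\leq r$ and $H_Z-A$ ample. Then there is $H$ such that $(Y,\Theta,H)$ is $(r',\ep)$-bounded and $H-\pi^*H_Z$ is ample. Here $Z$ may be a point and $\pi$ may be birational.
\item Let $(Y,\Theta,H)$ be $(r,\ep)$-bounded and let $D\geq0$ be $\Q$-Cartier with $\deg_HD\leq1/c$. Then $(Y,\Theta+D)$ is $\ep/2$-lc and $H-D$ is nef.
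\item Let $(Y,\Theta)$ be $\ep$-lc and let $\pi:Y\to Z$ be a contraction with $-K_Y$ big over $Z$ and $K_Y+\Theta\sim_{\Q}\pi^*A$, where $A$ is ample. Then there is a $\delta$-lc pair $(Z,\Delta_Z)$ such that $K_Z+\Delta_Z\sim_{\Q}2A$, and
$$a(D,Z,\Delta_Z)\leq a(E,Y,\Theta)/m$$
whenever $E$ lies over $D$ with multiplicity $m$.
\item Let $(Y,\Theta,H)$ be $(r,\ep)$-bounded with $Y$ $\Q$-factorial. Then $IK_Y$ is Cartier, and the Picard number of $Y$ is at most $r'$.
\end{enumerate}
\end{thm}

\begin{proof}
We explain how these forms follow from the original statements.

(1). The hypotheses define a $(\dim Y,r,\ep)$-Fano type fibration. By \cite[Theorems 1.2 and 1.3]{BirFib}, the total space of such a fibration, together with the boundary components of coefficient at least $1/2$, lies in a bounded family. Apply this to $\Theta+\frac12P$ and $2H_Z$, where $P$ is a general member of $\pi^*|H_Z|$. We get a very ample $H_0$ for which $Y$ and $P$ have bounded degree. So $mH_0-P$ is globally generated for a bounded $m$. Take $H:=(m+1)H_0$.

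(2). By \cite[Theorem 1.8]{BirBAB}, if $(Y,\Theta)$ is $\ep$-lc and $A$ is very ample of bounded volume, with $A-\Theta$ and $A-D$ pseudo-effective, then the log canonical threshold of $D$ with respect to $(Y,\Theta)$ is bounded away from zero. By (\ref{equdeg}), this applies with $A=(d+2)rH$ to every $D$ of degree at most $1$. Halving the threshold gives the first claim. Apply the first claim to an effective $D'\sim_{\Q}(\deg_HD)H-D$. When $\deg_HD$ is small, the cone theorem shows that $K_Y+\Theta+D'+2dH$ is nef, hence $(2d+2)H-D$ is nef. Enlarging $c$ gives the second claim.

(3). By \cite[Theorem 1.1]{BirSing}, the generalised pair on $Z$ given by the canonical bundle formula is generalised $2\delta$-lc, for some $\delta$ depending only on $d$ and $\ep$. So on a high smooth model $V$ of $Z$ we have $K_V+B_V+M_V\sim_{\Q}A$, where $M_V$ is nef and $(V,B_V)$ has log discrepancies at least $2\delta$. By the definition of the discriminant, $a(D,V,B_V)$ is the infimum of the numbers $a(E,Y,\Theta)/m$, and $B_V$ has effective pushforward to $Z$. As $M_V+A$ is nef and big, there is an effective $P\sim_{\Q}M_V+A$ such that $(V,B_V+P)$ has log discrepancies at least $\delta$. Let $\Delta_Z$ be the pushforward of $B_V+P$.

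(4). The first claim is \cite[Lemma 2.24]{BirComp}. The second holds because Betti numbers are bounded in a bounded family.
\end{proof}

\subsection{Curve classes}
A \emph{curve class} on $X$ is a linear form $\alpha$ on $\widetilde{\Pic}(X)_{\R}$ which takes integer values on $\widetilde{\Pic}(X)$ and non-negative values on pseudo-effective classes. In particular it vanishes on numerically trivial classes. We say that a smooth model $W$ \emph{carries} $\alpha$ if $\alpha$ vanishes on all the divisors, on higher smooth models, which are exceptional over $W$. Then every higher smooth model $W'$ carries $\alpha$, and $\alpha(K_{W'})=\alpha(K_W)$.

\begin{defi}
A curve class $\alpha$ is \emph{positive} if $\alpha(\phi^*K_V)<0$ for every dominant rational map $\phi:X\dto V$ with irreducible general fibers to a smooth projective variety of positive dimension.
\end{defi}

Birational maps $\phi$ are allowed here. If $\alpha$ is positive, then so is the curve class $\alpha\circ\phi^*$ on $V$.

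\subsection{Boundedness}

\begin{pro}\label{probounded}
Given $d\geq1$ and a rational number $\ep\in(0,1/2)$, there is $r=r(d,\ep)$ with the following property. Let $(W,\Delta)$ be a log smooth pair of dimension $d$, where $\Delta$ is big with coefficients at most $1-\ep$, and $K_W+\Delta$ is pseudo-effective. Let $\alpha$ be a positive curve class carried by $W$, and assume that
$$\eta:=\alpha(K_W+\Delta)\leq1/r.$$
Then there are a birational contraction $W\dto X'$ with $X'$ $\Q$-factorial and a divisor $H$ such that $(X',\Delta_{X'},H)$ is $(r,\ep/2)$-bounded and
$$\deg_H(K_{X'}+\Delta_{X'})\leq r\eta.$$
\end{pro}

\begin{proof}
We use induction on $d$. All the implied constants depend only on $d$ and $\ep$, and we assume that $\eta$ is small in terms of them.

\medskip

\emph{Step 1. A fibration.}
Let $t$ be the smallest number such that $K_W+t\Delta$ is pseudo-effective. We have $\alpha(K_W)\leq-1$ and
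$$0\leq\alpha(K_W+t\Delta)=t\eta+(1-t)\alpha(K_W).$$
So $1-\eta\leq t\leq1$. Set $B:=t\Delta$. Let $W\dto X_0\to Z$ be a good minimal model of $(W,B)$, and write $K_{X_0}+B_0\sim_{\Q}A$ with $A$ ample on $Z$. As $K_W+B$ is not big, $\dim Z<d$. As $B_0$ is big, $-K_{X_0}$ is big over $Z$.

Fix an effective $T_0\sim_{\Q}A$ on $Z$. Let $T\sim_{\Q}K_W+B$ be the effective divisor on $W$ whose pushforward to $X_0$ is the pullback of $T_0$. For a prime divisor $E$ on $W$, set
$$\sigma_E:=\ord_ET-\ord_ET_0=a(E,X_0,B_0)-a(E,W,B)\geq0,$$
where we used (\ref{equcrepant}). It vanishes when $E$ is a divisor on $X_0$. Since $W$ carries $\alpha$,
\begin{equation}\label{equcost}
\alpha(T_0)+\sum_E\sigma_E\,\alpha(E)=\alpha(K_W+B)\leq\eta.
\end{equation}
If $Z$ is a point, set $X':=X_0$, $Z':=Z$, $T':=0$, and go to Step 4.

\medskip

\emph{Step 2. A bounded model of the base.}
Let $(Z,\Delta_Z)$ be the $\delta$-lc pair given by Theorem \ref{thmbirkar}(3). Choose a log resolution $V$ of it such that every prime divisor on $W$ which does not dominate $Z$ lies over a divisor on $V$. Then $V$ carries the positive curve class induced by $\alpha$, which we still denote by $\alpha$. Add to $\Delta_Z$ a general effective divisor with small coefficients which is $\Q$-linearly equivalent to $A$. This keeps all the properties above, except that now $K_Z+\Delta_Z\sim_{\Q}3A$. Moreover the strict transform of $\Delta_Z$ on $V$ is big.

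For a prime divisor $D$ on $V$, set $a_D:=a(D,Z,\Delta_Z)$ and
$$c_D:=\min\{\sigma_E/m\,|\,\,E\subseteq W\text{ lies over }D\text{ with multiplicity }m\}.$$
If there is no such $E$, then $c_D=+\infty$ and $\alpha(D)=0$. If $D$ is a divisor on $Z$, then some divisor on $X_0$ lies over it, so $c_D=0$. For $E$ as above, $a_D\leq(1+\sigma_E)/m$. So $a_D-1\leq c_D$. Define
$$f_D:=\max\{a_D-1,\ \min\{c_D,\delta/2\}\}\in[0,c_D],$$
$$\Delta_V:=\sum_D(1-a_D+f_D)D,\qquad T_V:=3T_0+\sum_Df_DD.$$
Then $(V,\Delta_V)$ is log smooth, $\Delta_V$ is big with coefficients in $[0,1-\delta/2]$, and $K_V+\Delta_V\sim_{\Q}T_V\geq0$. We have $\alpha(D)=\sum m\,\alpha(E)$, where the sum is over the divisors $E\subseteq W$ lying over $D$. So (\ref{equcost}) gives $\alpha(K_V+\Delta_V)\leq3\eta$.

By induction there is a birational contraction $V\dto Y$ such that $(Y,\Delta_Y,H_Y)$ is $(O(1),\delta/4)$-bounded and $\deg_{H_Y}T_Y=O(\eta)$. Here $\Delta_Y$ and $T_Y$ are the pushforwards of $\Delta_V$ and $T_V$. In particular the coefficients of $T_Y$ are less than $\delta/2$. By the definition of $f_D$, this gives
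\begin{equation}\label{equcf}
c_D=f_D\quad\text{for every prime divisor $D$ on $Y$.}
\end{equation}

\medskip

\emph{Step 3. Moving the fibration to a bounded base.}
Let $W_2$ be a log resolution of $(W,B)$ which maps to $X_0$ and to $Y$. Let $B_2$ be the strict transform of $B$ plus $(1-\ep)$ times the reduced exceptional divisor. It is big, and
$$K_{W_2}+B_2\sim_{\Q}T_2:=T+\sum_{E\text{ exceptional}}(a(E,W,B)-\ep)E.$$
The coefficients in this sum are at least $\ep$, because $(W,B)$ is log smooth with coefficients at most $1-\ep$.

Let $W_2\dto X'\to Z'$ be a good minimal model of $(W_2,B_2)$ over $Y$. Its boundary $B'$ is big, and $(X',B')$ is $\ep$-lc. The morphism $Z'\to Y$ is birational, since $K_{W_2}+B_2$ has Kodaira dimension zero on the generic fiber. The pushforward of $T_2$ to $X'$ is the pullback of an effective $\Q$-divisor $T'$ on $Z'$, which is ample over $Y$.

By (\ref{equcrepant}), $\ord_ET'\leq\ord_ET_2$ for all $E$. For $E$ on $W$ this reads $\ord_ET'\leq\ord_ET_0+\sigma_E$. With (\ref{equcf}) we get $\ord_DT'\leq\ord_DT_0+f_D$ for every prime divisor $D$ on $Y$. In other words,
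\begin{equation}\label{equneg}
\ord_DT'+2\,\ord_DT_0\leq\ord_DT_Y
\end{equation}
for all $D$ on $Y$. On a common resolution, $T'+2T_0$ is nef over $Y$. By the negativity lemma, (\ref{equneg}) holds for all prime divisors $D$ over $Y$.

Let $D$ be a prime divisor on $Z'$. Pick a prime divisor $E$ on $X'$ lying over it, with multiplicity $m$. Apply (\ref{equcrepant}) to the contractions of $V$ to $Y$ and $Z$, and to the contractions of $W_2$ to $X'$ and $X_0$. We get
\begin{align*}
a(D,Y,\Delta_Y)+\ord_DT_Y&=a(D,Z,\Delta_Z)+3\,\ord_DT_0,\\
a(E,X',B')+m\,\ord_DT'&=a(E,X_0,B_0)+m\,\ord_DT_0.
\end{align*}
Together with (\ref{equneg}) and $a(D,Z,\Delta_Z)\leq a(E,X_0,B_0)/m$, these give
$$a(D,Y,\Delta_Y)\leq a(D,Z,\Delta_Z)+\ord_DT_0-\ord_DT'\leq a(E,X',B')/m\leq1.$$
So the pullback of $K_Y+\Delta_Y$ to $Z'$ is $K_{Z'}+\Theta$ with $\Theta\geq0$. By Theorem \ref{thmbirkar}(1), there is $H'$ such that $(Z',\Theta,H')$ is $(O(1),\delta/4)$-bounded and $H'-H_Y$ is ample. By (\ref{equneg}) and (\ref{equdeg}), $\deg_{H'}T'=O(\eta)$. By Theorem \ref{thmbirkar}(2), $H'-2T'$ is nef. So $H'-T'$ is ample.

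\medskip

\emph{Step 4. Conclusion.}
Apply Theorem \ref{thmbirkar}(1) to $(X',B')\to Z'$, where $B':=B_0$ if $Z$ is a point. We get $H$ such that $(X',B',H)$ is $(O(1),\ep)$-bounded. By (\ref{equdeg}), the pullback of $T'$ has $H$-degree $O(\eta)$, that is,
$$\deg_H(K_{X'}+B')=O(\eta).$$
A divisor on $X'$ which is exceptional over $W$ would appear in the pullback of $T'$ with coefficient at least $\ep$. So there is none, and $W\dto X'$ is a birational contraction.

Finally, $\Delta_{X'}=B'+(t^{-1}-1)B'$, and the last term has degree $O(\eta)$. By Theorem \ref{thmbirkar}(2), $(X',\Delta_{X'},2H)$ is $(O(1),\ep/2)$-bounded, and $K_{X'}+\Delta_{X'}$ has degree $O(\eta)$.
\end{proof}

\section{Slow groups on rationally connected varieties}\label{secslow}
We now prove Theorem \ref{thmslow}. Let $X$ be rationally connected of dimension $d\geq2$. Let $\Gamma\subseteq\Bir(X)$ be a slow group generated by a finite set $S=S^{-1}$ containing $1$.

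\subsection{Almost invariant line bundles}
We use the Diskant inequality of Boucksom, Favre and Jonsson \cite[Theorem F]{BFJ} in the following case. Let $L,M$ be nef with $(L^d)=(M^d)>0$, and set $x:=(M\cdot L^{d-1})/(L^d)\geq1$. Then
\begin{equation}\label{equdiskant}
L\geq\Big(x^{\frac1{d-1}}-\big(x^{\frac d{d-1}}-1\big)^{\frac1d}\Big)M.
\end{equation}

\begin{lem}\label{lemalmost}
For every $\zeta>0$ there is a big and semiample $\Q$-divisor $L$ on a smooth model $W$ of $X$ such that $gL\leq(1+\zeta)L$ for all $g\in S$.
\end{lem}

\begin{proof}
Let $L_0$ be ample, and set $L_{j+1}:=\frac1{\#S}\sum_{g\in S}gL_j$. Since $\Gamma$ is slow, $(L_j\cdot L_0^{d-1})$ grows subexponentially. By log-concavity, so does $(L_j^d)$. Hence for every $\ep>0$ there is $j$ with $(L_{j+1}^d)\leq(1+\ep)(L_j^d)$. Set $L:=L_j$.

The number $(L_{j+1}^d)$ is the average of the products $(g_1L\cdots g_dL)$ over all $d$-tuples in $S$. Each of them is at least $(L^d)$, by the Khovanskii--Teissier inequality. So $(gL\cdot L^{d-1})\leq(1+\ep(\#S)^d)(L^d)$ for all $g\in S$. For small $\ep$, the lemma follows from (\ref{equdiskant}).
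\end{proof}

\subsection{A curve class}\label{subseccurve}
Let $L$ and $W$ be as in Lemma \ref{lemalmost}. As $K_W$ is not pseudo-effective, we can rescale $L$ by a rational number so that $K_W+L$ is pseudo-effective and not big. Pick a general effective $\Delta\sim_{\Q}L$ with smooth support and coefficients at most $2/3$. Let $W\dto X_0\to Z$ be a good minimal model of $(W,\Delta)$.

Let $F$ be the geometric generic fiber of $X_0\to Z$, and let $e\geq1$ be its dimension. The pair $(F,\Delta_F)$ is $1/3$-lc, $\Delta_F$ is big, and $K_F+\Delta_F\sim_{\Q}0$. So $F$ is rationally connected \cite{ZhangQ}. By Theorem \ref{thmbirkar}(1), it has a very ample divisor $H_F$ whose volume is bounded in terms of $d$. Define a curve class on $X$ by
$$\alpha_1(D):=(D|_F\cdot H_F^{e-1}).$$

\begin{lem}\label{lemcurve}
Let $\phi:X\dto V$ be a dominant rational map to a smooth projective variety, and let $A$ be ample on $V$.
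\begin{enumerate}
\item The model $W$ carries $\alpha_1$. We have $\alpha_1(K_W+L)=0$ and $\alpha_1(L)\leq m_0$, where $m_0$ depends only on $d$.
\item We have $\alpha_1(\phi^*A)=0$ if and only if $\C(V)\subseteq\C(Z)$.
\item If $\phi$ has irreducible general fibers, then $\alpha_1(\phi^*K_V)\leq0$. The inequality is strict unless $\C(V)\subseteq\C(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). The class $\alpha_1$ vanishes on the divisors which are exceptional over $X_0$, and on pullbacks from $Z$. This gives the first two claims. Then $\alpha_1(L)=-\deg_{H_F}K_F\leq(e+1)(H_F^e)$.

(2). Both conditions say that $\phi$ is constant on $F$.

(3). We use weak positivity, in the spirit of \cite{ZhangQ}. Passing to a higher model of $V$ can only increase $\alpha_1(\phi^*K_V)$. So we may assume that every prime divisor on $W$ which does not dominate $V$ lies over a divisor on $V$. Let $W'\to W$ be a smooth model on which $\phi$ is a morphism. Then $\alpha_1$ vanishes on every divisor on $W'$ whose image in $V$ has codimension at least two.

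Since $L$ is nef and big, for a small rational $u>0$ there is a klt pair $(W',\Delta')$ with $\Delta'\sim_{\Q}L-u\phi^*A$. A multiple of $K_{W'}+L$ is effective. So the sheaf $\phi_*\mathcal O(k(K_{W'/V}+\Delta'))$ is non-zero for sufficiently divisible $k$. It is weakly positive by \cite[Theorem 1.1]{Fujino}. Hence for every $a\geq1$ there are $b\geq1$ and a divisor $E$, whose image in $V$ has codimension at least two, such that
$$abk(K_{W'/V}+\Delta')+b\,\phi^*A+E$$
is linearly equivalent to an effective divisor. Apply $\alpha_1$ and let $a\to\infty$. By (1), we get $\alpha_1(\phi^*K_V)\leq-u\,\alpha_1(\phi^*A)$. We conclude by (2).
\end{proof}

For $g\in\Gamma$, set $\alpha_g:=\alpha_1\circ g^{-1}$. Statements (2) and (3) of Lemma \ref{lemcurve} hold for $\alpha_g$, with the subfield $g\C(Z)$ in place of $\C(Z)$. If a smooth model $W'$ carries $\alpha_g$, then $\alpha_g(K_{W'})=\alpha_1(K_W)=-\alpha_1(L)$. So for $g\in S^j$,
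\begin{equation}\label{equsmall}
\alpha_g(K_{W'}+L)=\alpha_1(g^{-1}L)-\alpha_1(L)\leq m_0\big((1+\zeta)^j-1\big).
\end{equation}

\subsection{A linear representation}

\begin{proof}[Proof of Theorem \ref{thmslow}]
We first fix the constants. Let $r:=r(d,1/3)$ be as in Proposition \ref{probounded}. By Theorem \ref{thmbirkar}, there are a rational number $\tau\in(0,1]$ and integers $I$ and $n_0\geq d$, depending only on $d$, such that the following hold for every $(r,1/6)$-bounded $(Y,\Delta_Y,H)$ with $Y$ $\Q$-factorial of dimension $d$:
\begin{itemize}
\item $IK_Y$ is Cartier, and $(Y,(1+\tau)\Delta_Y,2H)$ is $(2^dr,1/12)$-bounded;
\item if $\widehat Y\to Y$ is a birational morphism with $\widehat Y$ $\Q$-factorial, whose exceptional divisors satisfy $a(E,Y,(1+\tau)\Delta_Y)\leq1$, then $\widehat Y$ has Picard number at most $n_0$.
\end{itemize}
Pick $\zeta>0$ such that
$$\eta_0:=m_0\big((1+\zeta)^{n_0}-1\big)\leq\min\Big\{\frac1{r(\#S)^d},\ \frac{\tau}{2I}\Big\}.$$
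We carry out the construction of Section \ref{subseccurve} with this $\zeta$.

Consider the fields $\mathcal K_j:=\bigcap_{g\in S^j}g\C(Z)$. They decrease, they are algebraically closed in $\C(X)$, and $\mathcal K_{j+1}=\bigcap_{g\in S}g\mathcal K_j$. As $\dim Z<d$, we have $\mathcal K_j=\mathcal K_{j+1}$ for some $j<d$. So $\mathcal K_d$ is $\Gamma$-invariant.

\medskip

\emph{Case 1: $\mathcal K_d\neq\C$.} Then $\Gamma$ preserves a fibration $X\dto R$ with $\C(R)=\mathcal K_d$ and $0<\dim R<d$. The fibrations defined by the fields $g\C(Z)$, $g\in S^d$, are fibrations over $R$ with rationally connected general fibers. These fibers are contracted by the relative maximal rationally connected fibration $X\dto R'$ over $R$. So $\C(R')\subseteq\mathcal K_d$, which means that $X\dto R$ has rationally connected general fibers. The theorem holds with the trivial homomorphism.

\medskip

\emph{Case 2: $\mathcal K_d=\C$.} By Lemma \ref{lemcurve}(3), the curve class $\alpha:=\sum_{g\in S^d}\alpha_g$ is positive. Let $W'\to W$ be a smooth model carrying $\alpha_g$ for all $g\in S^{n_0}$. Pick a general effective $\Delta'\sim_{\Q}L$ on $W'$ with smooth support and coefficients at most $2/3$. By (\ref{equsmall}), $\alpha(K_{W'}+\Delta')\leq1/r$. By Proposition \ref{probounded}, there is a birational contraction $W'\dto Y$ such that $Y$ is $\Q$-factorial and $(Y,\Delta_Y,H)$ is $(r,1/6)$-bounded, where $\Delta_Y$ is the pushforward of $\Delta'$.

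Let $\mathcal E$ be the set of prime divisors $E$ on $W'$ which are exceptional over $Y$ and satisfy $\alpha_g(E)\neq0$ for some $g\in S^{n_0}$. We claim that
\begin{equation}\label{equextract}
a(E,Y,(1+\tau)\Delta_Y)\leq1\quad\text{for all }E\in\mathcal E.
\end{equation}
Pick an effective $T\sim_{\Q}K_{W'}+\Delta'$. As $\alpha_g(E)$ is a positive integer, (\ref{equsmall}) gives $\ord_ET\leq\alpha_g(T)\leq\eta_0$. By (\ref{equcrepant}), $a(E,Y,\Delta_Y)\leq1+\eta_0$. If $a(E,Y,0)\leq1$, then (\ref{equextract}) is clear. Otherwise $a(E,Y,0)\geq1+1/I$, and
\begin{align*}
a(E,Y,(1+\tau)\Delta_Y)&=(1+\tau)a(E,Y,\Delta_Y)-\tau a(E,Y,0)\\
&\leq1+2\eta_0-\tau/I\leq1.
\end{align*}
This proves the claim.

Let $\widehat Y\to Y$ be a $\Q$-factorial model whose exceptional divisors are those in $\mathcal E$. Its Picard number is at most $n_0$. For $g\in S^{n_0}$, the class $\alpha_g$ vanishes on all divisors exceptional over $\widehat Y$, so it is determined by a linear form on $N^1(\widehat Y)_{\R}$. Hence the increasing sequence of non-zero spaces
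$$U_j:={\rm Span}_{\R}\{\alpha_g|\,\,g\in S^j\}$$
satisfies $\dim U_{n_0}\leq n_0$. So $U_j=U_{j+1}$ for some $j<n_0$, and this space is $\Gamma$-invariant. We get a representation $\Gamma\to\GL(U_j)$ whose kernel $\Gamma_1$ fixes $\alpha_1$.

By Lemma \ref{lemcurve}(2), applied to maps to $\P^1$, the group $\Gamma_1$ preserves $\C(Z)$. If $\dim Z>0$, we are done with $R:=Z$.

If $Z$ is a point, then $F=X_0$ and $(gH_F\cdot H_F^{d-1})=(H_F^d)$ for all $g\in\Gamma_1$. By (\ref{equdiskant}) for $g$ and $g^{-1}$, the classes $gH_F$ and $H_F$ are numerically equivalent. On a smooth rationally connected variety, numerical and linear equivalence coincide. So $gH_F=H_F$ in $\widetilde{\Pic}(X)$, and $\Gamma_1$ embeds in $\PGL(H^0(X_0,H_F))$. Since $h^0(X_0,H_F)\leq(H_F^d)+d$, this is a linear group of bounded dimension.
\end{proof}

\section{Proof of the Tits alternative}\label{secproof}

\subsection{Virtually solvable groups}
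Having no free subgroup passes to subgroups and to quotients. We also need the following standard facts.

\begin{lem}\label{lemgroup}
\leavevmode
\begin{enumerate}
\item A subgroup of $\GL_n(\C)$ with no free subgroup is $c$-virtually solvable, with $c$ depending only on $n$.
\item If $N$ and $G/N$ are $c$-virtually solvable, then $G$ is $c'$-virtually solvable, with $c'$ depending only on $c$.
\item If all finitely generated subgroups of $G$ are $c$-virtually solvable, then so is $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) is the theorem of Tits \cite{Tits}, with the classical bounds of Zassenhaus and Platonov for virtually solvable linear groups \cite[Chapters 3 and 10]{Wehrfritz}.

For (2), we may assume that $G/N$ is solvable of derived length at most $c$. The largest solvable normal subgroup $N_0$ of $N$ has bounded index and bounded derived length, and it is normal in $G$. The centralizer of $N/N_0$ in $G$ has bounded index and is solvable of bounded derived length.

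For (3), note that $G$ embeds in an ultraproduct of its finitely generated subgroups, and that this ultraproduct is $c$-virtually solvable.
\end{proof}

\subsection{Rationally connected varieties}

\begin{proof}[Proof of Theorem \ref{thmmain} for rationally connected $X$]
We use induction on $d$, for all algebraically closed fields of characteristic zero at once. When $d=1$, we have $\Bir(X)=\PGL_2(\bk)$. In this proof, a group is called \emph{small} if it is $c$-virtually solvable with $c$ bounded in terms of $d$.

Let $G\subseteq\Bir(X)$ have no free subgroup. By Lemma \ref{lemgroup}(3), we may assume that $G$ is finitely generated. Then $X$ and $G$ are defined over a countable field, so we may assume that $\bk=\C$. Lemma \ref{lemgroup}(1) settles the case $d=1$. Let $d\geq2$, and let $G_0\subseteq G_1\subseteq G$ be as in Theorem \ref{thmchar}. The index of $G_1$ is at most $d!$ and $G_1/G_0$ is abelian. By Lemma \ref{lemgroup}(2) and (3), it suffices to show that every finitely generated subgroup $\Gamma\subseteq G_0$ is small.

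The group $\Gamma$ is slow. Let $\Gamma_1$ be the kernel of the homomorphism in Theorem \ref{thmslow}. By Lemma \ref{lemgroup}(1), $\Gamma/\Gamma_1$ is small, and so is $\Gamma_1$ if it embeds in $\GL_n(\C)$. Otherwise $\Gamma_1$ preserves a fibration $X\dto R$ whose base and geometric generic fiber $F$ are rationally connected of dimension less than $d$. The kernel of $\Gamma_1\to\Bir(R)$ embeds in $\Bir(F)$. By induction, the kernel and the image of this homomorphism are small. By Lemma \ref{lemgroup}(2), $\Gamma$ is small.
\end{proof}

\subsection{The general case}
We follow the reduction used by Prokhorov and Shramov \cite{PS} for finite groups.

\begin{proof}[Proof of Theorem \ref{thmmain}]
We may enlarge $\bk$ so that it is uncountable. Let $X\dto Z$ be the maximal rationally connected fibration. It gives a homomorphism $\Bir(X)\to\Bir(Z)$ whose kernel embeds in the birational group of the geometric generic fiber. This fiber is rationally connected, and $Z$ is not uniruled by \cite{GHS}. By the previous case and Lemma \ref{lemgroup}(2), it remains to treat $\Bir(Z)$.

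By \cite[Section 4]{PS}, we may choose $Z$ to be a $\Q$-factorial projective variety all of whose birational self-maps are isomorphisms in codimension one. Then $\Bir(Z)$ acts linearly on the finite dimensional space $N^1(Z)_{\R}$. An element of the kernel sends an ample divisor to an ample divisor, so it is an automorphism. The automorphisms fixing an ample class form an algebraic group with finitely many components. Its identity component is an abelian variety, because $Z$ is not uniruled. Thus $\Bir(Z)$ is an extension of a linear group by a virtually abelian group. We conclude by Lemma \ref{lemgroup}(1) and (2).
\end{proof}

\end{document}
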